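\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks

\begin{document}
\title[Topological mixing for the De Gregorio model]{Topological Mixing below $H^{3/2}$ for the De Gregorio Modification of the Constantin--Lax--Majda Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Jia, Stewart and \v Sver\'ak conjectured that generic smooth solutions of the De Gregorio model on the torus relax to a ground state, and they expected far more complicated dynamics at the regularity $H^{3/2}$. We prove that below this exponent the flow is chaotic, for large data and without symmetry. On the invariant cone of $H^s$ data with zero mean and at most two sign changes, $1\le s<3/2$, the flow is topologically mixing modulo rotations, and a generic solution is global and has a dense orbit. For $s=3/2$ a generic solution is global and accumulates at ground states of every amplitude. More generally, whatever the number of zeros, any state that relaxes forward in time can be joined to any state that relaxes backward in time, up to an arbitrarily small error in $H^s$, $s<3/2$. The proof combines a Lyapunov functional, which identifies the basin of the ground states, with a shadowing lemma.
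\end{abstract}
\maketitle

{\bf Key words:} De Gregorio model, ground states, instability, topological mixing, dense orbits.

{\bf MSC 2020:} 35B35, 35B40, 35Q35, 37L15.

\section{Introduction}

Constantin, Lax and Majda \cite{CLM} introduced the equation $\omega_t=\omega H\omega$ as a model of vortex stretching. De Gregorio \cite{DG} restored the transport term, which gives
\begin{equation}\label{DG}
\omega_t+u\omega_x=u_x\omega,\qquad u_x=H\omega,\qquad
H\omega(x)=\frac1{2\pi}\,\mathrm{p.v.}\!\int_{-\pi}^{\pi}\cot\frac{x-y}2\,\omega(y)\,dy .
\end{equation}
We work on $\T=\mathbb R/2\pi\mathbb Z$. The mean of $\omega$ is conserved, and \emph{all data in this paper have zero mean}. Adding a function of time to $u$ only rotates the solution, so we compare states by
\[
\dist_s(f,g)=\min_{a\in\T}\|f-g(\cdot-a)\|_{H^s}.
\]
The functions $b\sin k(x-a)$ are steady. They are called ground states if $k=1$ and excited states if $k\ge2$.

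On the real line smooth solutions can blow up \cite{CHH}; see \cite{EJ} for rougher data. On $\T$, global regularity was proved for data of one sign in \cite{LLR}, and for odd data with one sign on a half period in \cite{Chen}; see also \cite{HQS}. Chen \cite{Chen} also found blowup in the latter class for data in $H^s$, for every $s<3/2$.

Following the computations of \cite{OSW}, Jia, Stewart and \v Sver\'ak \cite{JSS} conjectured that generic smooth solutions converge to a ground state in $H^s$, $s<3/2$. They proved this near the ground states, and Lei, Liu and Ren \cite{LLR} gave an energy proof. Guo and Jiu \cite{GJ} showed that $-\sin2x$ is stable under one class of perturbations and unstable under another. Pascual-Caballo \cite{PC} proved that every excited state is unstable in the sense of Hadamard.

These results on stability and instability describe solutions while they are close to a steady state. Two global questions were raised in \cite{JSS}: whether $H^{3/2}$ data allow much more complex dynamics, and whether there is any good conserved quantity. We study both for large data.

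Let $\mathcal B^+$ (respectively $\mathcal B^-$) be the set of smooth data whose solution exists for all positive (negative) times and satisfies $\dist_1(\omega(t),b\sin x)\to0$ as $t\to+\infty$ ($t\to-\infty$) for some $b>0$. Let $\mathcal K^s$ be the set of $f\in H^s$ of zero mean for which $\T$ splits into two arcs, with $f\ge0$ on one and $f\le0$ on the other. This is a closed cone, invariant under the flow. We call $f$ \emph{two-nodal} if it is smooth and has exactly two zeros, both simple.

\begin{theorem}\label{connect}
Let $1\le s<3/2$, $f\in\mathcal B^+$, $g\in\mathcal B^-$ and $\varepsilon>0$. For every sufficiently large $T$ there is a smooth solution of \eqref{DG} on $[0,T]$ with
\[
\|\omega(0)-f\|_{H^s}<\varepsilon,\qquad \dist_s(\omega(T),g)<\varepsilon .
\]
Every two-nodal function belongs to $\mathcal B^+\cap\mathcal B^-$. If $f$ and $g$ are two-nodal, then $\omega$ can be taken two-nodal, and it is then global.
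\end{theorem}

\begin{theorem}\label{mixing}
Let $1\le s<3/2$.
\begin{enumerate}
\item The flow on $\mathcal K^s$ is topologically mixing modulo rotations. That is, if $\mathcal U,\mathcal V\subset\mathcal K^s$ are nonempty and relatively open, then for every large $T$ there is a global smooth solution with $\omega(0)\in\mathcal U$ and a rotation of $\omega(T)$ in $\mathcal V$.
\item For a residual set of data in $\mathcal K^s$ the solution exists for all $t\ge0$, and
\[
\liminf_{t\to\infty}\dist_s(\omega(t),g)=0\qquad\text{for every }g\in\mathcal K^s .
\]
\item For a residual set of data in $\mathcal K^{3/2}$ the $H^1$ solution exists for all $t\ge0$, and $\liminf_{t\to\infty}\dist_1(\omega(t),b\sin x)=0$ for every $b\ge0$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{nointegral}
Let $1\le s<3/2$. A continuous, rotation invariant function on $\mathcal K^s$ that is conserved, or merely nonincreasing, along smooth solutions is constant.
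\end{corollary}

The proofs need a description of $\mathcal B^+$. We call a zero $x_0$ of $f$ a \emph{source} if $Hf(x_0)>0$ and a \emph{sink} if $Hf(x_0)<0$. Let $\mathcal X^+$ be the set of smooth $f$ that have exactly one source, which is a simple zero, and whose other zeros are all sinks. There may be any number of sinks.

\begin{theorem}\label{basin}
A smooth datum lies in $\mathcal B^+$ if and only if its solution belongs to $\mathcal X^+$ at some time. If $\omega_0\in\mathcal X^+$ has its source at $x_0$, then $b=-\omega_0'(x_0)$ is positive and
\[
\dist_1(\omega(t),b\sin x)\le Ce^{-bt/3},\qquad \|\omega(t)\|_{H^{3/2}}\le C\qquad(t\ge0).
\]
\end{theorem}

\begin{remark}
The exponent $3/2$ is sharp. For $s>3/2$ the slopes at two simple zeros are conserved and depend continuously on the data in $H^s$, so Theorem \ref{mixing}(1) fails. In Theorem \ref{mixing}(2) one cannot expect all solutions to be global, because of the blowup in \cite{Chen}.
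\end{remark}

\begin{remark}
If $\omega(x,t)$ is a solution, so is $\omega(kx,t)$. Hence Theorem \ref{mixing} holds in the cone $\{f(kx):f\in\mathcal K^s\}$, which contains the excited state $-\sin kx$. For $k=2$ the perturbations are $\pi$-periodic, like those for which \cite{GJ} proves stability in a weighted norm. In $H^s$, $s<3/2$, arbitrarily small perturbations of this kind come close to every state of the cone.
\end{remark}

\begin{remark}
We do not prove that $\mathcal B^\pm$ are dense among all data. The competition between several persistent sources is not treated here. If the conjecture of \cite{JSS} holds in full, then Theorem \ref{connect} and the argument of Section \ref{sec6} extend Theorem \ref{mixing}(2) to all $H^s$ data of zero mean.
\end{remark}

The mechanism is as follows. Near the source, fine scales of the datum expand and later determine the solution. Near the sinks, the past is compressed. Fine scales are small in $H^s$ for $s<3/2$, so one can hope to prescribe the past and the future independently. To do this we follow $f$ forward and $g$ backward until both are near the same ground state, and glue them there. The gluing error is of size $e^{-T/3}$, while the linearized flow can amplify $H^1$ errors faster than this. We therefore split the error into two parts. One decays in the weighted norm of \cite{LLR}. The other may grow, but its forcing is quadratically small.

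Theorem \ref{basin} rests on a Riccati equation for $H\omega-i\omega$. The positive commutator in that equation comes from Bauer, Kolev and Preston \cite{BKP}, who used it for a related model. From it we build a Lyapunov functional by convexity and Hopf's lemma. We also use the density $\omega_x^2/\omega$ of \cite{LLR}, with a weight as in \cite{Chen}, and the quadratic form of \cite{JSS}.

Section \ref{sec2} collects preliminaries, and Section \ref{sec3} constructs the Lyapunov functional. Sections \ref{sec4}, \ref{sec5} and \ref{sec6} prove Theorems \ref{basin}, \ref{connect} and \ref{mixing}. The Appendix contains a Fourier computation. Constants $C,c>0$ may change from line to line.

\section{Preliminaries}\label{sec2}

We write $[a,b]=ab_x-a_xb$, $D_t=\partial_t+u\partial_x$, and
\[
\zeta=e^{ix},\qquad w=\cot\tfrac x2,\qquad \rho=\frac1{1-\cos x},\qquad\text{so that }w'=-\rho,\ \ \rho'=-\rho w .
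\]
Equation \eqref{DG} reads $\omega_t+[u,\omega]=0$, and it implies
\begin{equation}\label{Dt}
D_t\omega=u_x\omega,\qquad D_t\omega_x=\omega H\omega_x .
\end{equation}
Thus zeros move with the flow and keep their slopes. The maps $\omega\mapsto\lambda\omega(x,\lambda t)$ and
\[
\mathcal R\omega(x,t)=-\omega(x+\pi,-t)
\]
send solutions to solutions, and $\mathcal R$ fixes $-\sin x$.

If $f$ has mean $\bar f$, then $2H(fHf)=(Hf)^2-f^2+\bar f^2$. In particular
\begin{equation}\label{cotlar}
-\int wfHf=\pi\big(Hf(0)^2+\bar f^2\big)\qquad\text{if }f(0)=0 .
\end{equation}
If $F=\sum_{j\ge1}c_j(\zeta^j-1)$, then $F=2i\sin\frac x2\sum_{m\ge1}\big(\sum_{j\ge m}c_j\big)e^{i(m-1/2)x}$. Therefore
\begin{equation}\label{iso}
\int\rho(\Re F)^2=\int\rho(\Im F)^2=2\pi\sum_{m\ge1}\Big|\sum_{j\ge m}c_j\Big|^2 .
\end{equation}

Data in $H^1$ have a unique local solution \cite{OSW}. A smooth solution continues as long as $\|\omega\|_{L^\infty}$ stays bounded; see \cite{BKP} and \cite[Section 2]{JSS}.

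\begin{lemma}\label{cont}
Let $\omega$ be a smooth solution on $[0,T]$ and let $s\ge1$. Data close enough to $\omega(0)$ in $H^s$ have solutions on $[0,T]$ that stay arbitrarily close to $\omega$ in $H^s$. The same holds backward in time.
\end{lemma}
\begin{proof}
The difference $\phi$, with velocity $v$, solves $\phi_t+[u+v,\phi]+[v,\omega]=0$. The standard commutator estimate gives $\frac d{dt}\|\phi\|_{H^s}\le C(\|\omega\|_{H^{s+1}}+\|\phi\|_{H^s})\|\phi\|_{H^s}$. This proves the claim for smooth data, and the general case follows by approximation.
\end{proof}

For a smooth solution $\omega\not\equiv0$ set
\[
V=u_x-i\omega=\sum_{j\ge1}V_j\zeta^j,\qquad a_j=\frac{V_j}j,\qquad F_m=\sum_{j\ge m}a_j\zeta^{j-m}.
\]
The function $V$ is holomorphic in the unit disc and vanishes at its center.

\begin{lemma}\label{riccati}
We have
\begin{equation}\label{ric}
D_tV=\tfrac12V^2-P,\qquad P=\tfrac12\sum_{j,k\ge1}\min(j,k)^2a_j\bar a_k\zeta^{j-k}=\tfrac12\sum_{m\ge1}(2m-1)|F_m|^2>0 .
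\end{equation}
Along any particle trajectory the following hold.
\begin{enumerate}
\item If $u_x\le0$ at time $t_0$, then $u_x<0$ at all later times.
\item If $\omega\ne0$, then $\sup_{t\ge t_0}|\omega|$ is at most the value of $(\omega^2+(u_x)_+^2)/|\omega|$ at time $t_0$.
\item If $\omega\ne0$ and the solution is global, then $u_x<0$ eventually.
\end{enumerate}
\end{lemma}
\begin{proof}
Applying $H$ to \eqref{DG} gives $D_tu_x=\frac12(u_x^2-\omega^2)-P$ with $P=H(u\omega_x)-uH\omega_x$. Write $u=\sum\hat u_j\zeta^j$, so that $\hat\omega_k=-|k|\hat u_k$ and $\hat u_j=a_j/2i$ for $j\ge1$. Then
\[
P=\sum_{j,k\in\mathbb Z}k|k|\big(\operatorname{sgn}k-\operatorname{sgn}(j+k)\big)\hat u_j\hat u_k\zeta^{j+k}.
\]
Only frequencies of opposite signs contribute, and collecting them gives \eqref{ric}. If $P$ vanished at a point, all $F_m$ would vanish there, and so would all $a_j$.

Statement (1) follows from the equation for $u_x$. For (2), note that $D_t\log(|V|^2/|\omega|)=-2Pu_x/|V|^2$. So $|V|^2/|\omega|$ decreases while $u_x>0$, and $|\omega|$ decreases afterwards. For (3), if $u_x\ge0$ forever then $|\omega|$ is nondecreasing, which contradicts $D_t(u_x/|\omega|)\le-|\omega|/2$.
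\end{proof}

If $\bar u$ is the mean of $u$, the Fourier form of \eqref{ric} is
\begin{equation}\label{fourier}
\dot V_m=-im\bar uV_m+\frac12\sum_{j+k=m}\Big(1-\frac kj\Big)V_jV_k+\frac12\sum_{l\ge1}\Big(\frac{m+l}l-\frac l{m+l}\Big)V_{m+l}\bar V_l .
\end{equation}
The quadratic form in the next lemma is conserved by the linearized flow \cite{JSS}. The lemma is proved in the Appendix.

\begin{lemma}\label{Jlem}
The quantity $\mathcal J=\sum_{n\ge2}(n-1)^2(n+1)|V_n|^2$ satisfies $|\mathcal J'|\le C\dist_1(\omega,\sin x)\,\mathcal J$.
\end{lemma}

Now let $\eta$ be smooth, with zero mean and $\eta(0)=0$. Define $v$ by $v_x=H\eta$, $v(0)=0$. The linearization at $-\sin x$ is $L\eta=-[\sin x,\eta+v]$. Write $H\eta-i\eta=\sum_{n\ge1} (y_n/n)\zeta^n$ and put
\[
\|\eta\|_Z^2=(\Re y_1)^2+\sum_{n\ge2}|y_n|^2 .
\]
Since $\eta(0)=0$ means $\sum\Im y_n/n=0$, this norm is equivalent to $\|\eta\|_{H^1}$. If also $\eta_x(0)=0$, put
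\[
\|\eta\|_Y^2=\int\rho\,\eta_x^2-2\pi\,H\eta_x(0)^2 .
\]
We denote the associated bilinear forms by $(\cdot,\cdot)_Z$ and $(\cdot,\cdot)_Y$. Note that $(1-\cos x,\eta)_Y=0$. Up to a constant factor, $\|\cdot\|_Y$ is the norm $\tilde Y$ of \cite[Section 3]{LLR}, where it is proved that
\begin{equation}\label{LLR}
c\int\rho\,\eta_x^2\le\|\eta\|_Y^2,\qquad (L\eta,\eta)_Y\le-\tfrac38\|\eta\|_Y^2 .
\end{equation}

\begin{lemma}\label{lin}
We have $(L\eta,\eta)_Z\le\frac35\|\eta\|_Z^2$. If $z$ is smooth and $z(0)=0$, then
\[
|([z,\eta],\eta)_Z|\le C\|z\|_{H^2}\|\eta\|_Z^2,\qquad |([z,\eta],\eta)_Y|\le C\|z\|_{H^2}\|\eta\|_Y^2,
\]
where the second estimate assumes $\eta_x(0)=0$.
\end{lemma}
\begin{proof}
Let $d_n=(n-1)^2(n+1)/(2n^2)$. By \eqref{fourier}, the equation $\eta_t=L\eta$ gives $\dot y_n=d_{n+1}y_{n+1}-d_{n-1}y_{n-1}$ for $n\ge2$, and $\Re\dot y_1=d_2\Re y_2$. Since $d_1=0$ and
\[
0<d_{n+1}-d_n=\frac12+\frac{n^2-n-1}{2n^2(n+1)^2}<\frac35,
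\]
the first claim follows from the Cauchy--Schwarz inequality.

Next, $[z,\eta]_x=z\eta_{xx}-z_{xx}\eta$. Integration by parts gives the estimate in $Z$. For the estimate in $Y$ it gives
\begin{align*}
\int\rho\,[z,\eta]_x\eta_x&=-\frac12\int(\rho z)_x\eta_x^2-\int\rho z_{xx}\eta\eta_x,\\
2\pi H([z,\eta]_x)(0)&=\int(wz)_x\eta_x+\int wz_{xx}\eta .
\end{align*}
Now use $|z|\le|x|\,\|z_x\|_{L^\infty}$ and $|\eta|\le C|x|^{3/2}\|\eta\|_Y$.
\end{proof}

\section{A Lyapunov functional}\label{sec3}

Let $\omega_0\in\mathcal X^+$, with lifespan $T_*$. We use the gauge in which the source stays at $x=0$, so that $u(0,t)=0$.

By Lemma \ref{riccati}(1), the sinks remain sinks. The source remains a source. Otherwise, a moment later all zeros would be sinks, and the curve $V(\T)$ would avoid $[0,\infty)$. Its winding number about the origin would then be zero, although $V$ vanishes at the center of the disc.

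So the curve meets $[0,\infty)$ only at $x=0$, and its winding number is the sign of $b=-\omega_x(0)$. Hence $b>0$, and $V/\zeta$ has no zero in the closed disc. By scaling we take $b=1$. There is a smooth argument $\beta$ of $V$ with $\beta(0)=0$, $\beta(2\pi)=2\pi$, and $0<\beta<2\pi$ in between.

\subsection{Equations at the source}
Let $\sigma,u_2,u_3,P_0$ be the values of $u_x,u_{xx},u_{xxx},P$ at $x=0$. Set
\[
\nu_m=\sum_{j>m}(j-m)a_j,\qquad \tau_m=\nu_{m-1}-\nu_m,\qquad S_0=\sum_{m\ge1}|\nu_m|^2,\qquad S=\sum_{m\ge1}m|\nu_m|^2 .
\]
Then $\nu_0=\sigma$. At $\zeta=1$ we have $F_m=\tau_m$ and $\partial_\zeta F_m=\nu_m$. For $j\ge l$,
\[
l^2(j-l)^2=j^2l^2-2jl+l^2-12\sum_{m\ge1}m(j-m)_+(l-m)_+ .
\]
It follows that $P_{xx}(0)=-\frac12(1+u_2^2)+\sigma^2-P_0+6S$. Evaluating \eqref{ric} and its second derivative at $x=0$, we obtain
\begin{equation}\label{ode}
\sigma'=\tfrac12\sigma^2-P_0,\qquad u_3'+\sigma u_3=-1-P_{xx}(0)=\tfrac12(u_2^2-1)-\sigma^2+P_0-6S .
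\end{equation}
Since $2\Re(\bar\tau_m\nu_m)=|\nu_{m-1}|^2-|\nu_m|^2-|\tau_m|^2$, summation by parts gives
\begin{equation}\label{Q}
Q:=\sum_{m\ge1}(2m-1)\Re(\bar\tau_m\nu_m)=\sigma'+S_0 .
\end{equation}

\subsection{A damped density}
For smooth periodic $f$ let
\[
\langle f\rangle=\frac1{2\pi}\,\mathrm{p.v.}\!\int\rho\,(f-f(0))=-Hf_x(0).
\]
We use three properties, for functions that are smooth up to the boundary of the disc.
\begin{itemize}
\item[(a)] If $K$ is holomorphic, then $\langle\Re K\rangle=-\Im K_x(0)$ and $\langle\Im K\rangle=\Re K_x(0)$.
\item[(b)] If $f$ is subharmonic, then $\langle f\rangle\ge-\partial_rf|_{\zeta=1}$, by comparison with the harmonic extension of its boundary values.
\item[(c)] If $f>0$, then $\langle f\rangle=f(0)\big(\langle\log f\rangle+\langle\Phi(f/f(0))\rangle\big)\ge f(0)\langle\log f\rangle$, where $\Phi(z)=z-1-\log z$.
\end{itemize}
Define the smooth positive functions
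\[
A=\frac{1-\cos x}{|V|-u_x},\qquad B=|V|A=\frac{1-\cos x}{1-\cos\beta},\qquad \gamma=\frac{|V|}2+\frac P{|V|} .
\]
Here $A(0)=\sigma$, and $\gamma_0:=\gamma(0)=\sigma-\sigma'/\sigma\ge\sigma/2$.

By \eqref{ric}, $D_t(|V|-u_x)=(u_x+\gamma)(|V|-u_x)$. Equivalently, $(\rho A)_t+(u\rho A)_x=-\gamma\rho A$. The function $u\rho A$ is a constant multiple of $w$ plus a smooth periodic function. So its derivative is a multiple of $\rho$ plus a smooth function of zero mean, and it does not contribute to $\langle\cdot\rangle$. Thus
\begin{equation}\label{Aprime}
\frac d{dt}\langle A\rangle=-\langle\gamma A\rangle .
\end{equation}

For $0<x<2\pi$ define $\beta_*\in(0,2\pi)$ by $\cot(\beta_*/2)=\sigma w-u_2$. Put
\[
\mathcal D=\int_{\beta_*}^{\beta}\frac{\beta-\vartheta}{1-\cos\vartheta}\,d\vartheta\ge0,\qquad
\mathcal G=\frac1{2\pi}\int\rho\,\big(\Phi(A/\sigma)+\mathcal D\big)\ge0,
\]
\[
\Sigma=\sigma^2-2\sigma-1+3u_2^2-2\sigma u_3 .
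\]

\begin{lemma}\label{static}
We have
\[
2\langle A\rangle=\Sigma+2(1-\sigma)+2\sigma\mathcal G,\qquad
2\langle\gamma A\rangle\ge\gamma_0\Sigma-2Q+\frac{4(1-\sigma)P_0}\sigma .
\]
\end{lemma}
\begin{proof}
Let $\ell=(u_2+i)/\sigma$, the value of $V_x/V$ at $x=0$, and let $\Theta=\cos\frac x2-\ell\sin\frac x2$. Then
\[
\arg\Theta=-\frac{\beta_*}2,\qquad \frac{1-\cos x}{1-\cos\beta_*}=\sigma^2|\Theta|^2 .
\]
Taylor's formula for the convex function $-\log(1-\cos\vartheta)$ gives
\begin{equation}\label{logB}
\log B=\log(\sigma^2|\Theta|^2)-(\sigma w-u_2)(\beta-\beta_*)+\mathcal D .
\end{equation}
Since $\Im\ell>0$, the function $e^{ix/2}\Theta=\frac12\big((1+i\ell)\zeta+1-i\ell\big)$ has no zero in the closed disc. By (a),
\[
\langle\log|\Theta|^2\rangle=\frac1\sigma-1,\qquad \langle\log|V|\rangle=1-\frac1\sigma .
\]
The function $\mathcal F=\log(V\Theta^2/\sigma)$ is holomorphic in the disc, and its imaginary part on $\T$ is $\beta-\beta_*$. Near $x=0$,
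\[
\mathcal F=f_2x^2+O(x^3),\qquad f_2=\frac{V_{xx}(0)}{2\sigma}-\frac34\ell^2-\frac14 .
\]
As $w=i(\zeta+1)/(\zeta-1)$, the function $K=(\sigma w-u_2)\mathcal F$ is holomorphic and smooth up to the boundary, with $K_x(0)=2\sigma f_2$. Applying (a) to \eqref{logB}, and noting that $\mathcal D(0)=0$, we get
\[
2\sigma\langle\log B\rangle=2(1-\sigma)-4\sigma^2\Re f_2+2\sigma\langle\mathcal D\rangle=\Sigma+2\sigma\langle\mathcal D\rangle .
\]
The first formula now follows from (c) and $\log A=\log B-\log|V|$.

For the second, write $\gamma A=\Gamma B$, where
\[
\Gamma=\frac12+\frac P{|V|^2}=\frac12+\frac12\sum_{m\ge1}(2m-1)\Big|\frac{F_m}{V/\zeta}\Big|^2 .
\]
The last expression extends $\Gamma$ to the disc as a sum of squared moduli of holomorphic functions. So $\log\Gamma$ is subharmonic. At $\zeta=1$ we have $\Gamma=\gamma_0/\sigma$ and $\sigma^2\partial_r\Gamma=Q-2(1/\sigma-1)P_0$. By (c) and (b),
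\[
2\langle\gamma A\rangle\ge2\gamma_0\sigma\big(\langle\log B\rangle+\langle\log\Gamma\rangle\big)\ge\gamma_0\Sigma-2\sigma^2\partial_r\Gamma|_{\zeta=1}.\qedhere
\]
\end{proof}

\begin{proposition}\label{lyap}
The functional
\[
\mathcal L=2\langle A\rangle+2\sigma u_3+\tfrac12\sigma^2+2\sigma-\log\sigma-\tfrac12
=\tfrac32(\sigma-1)^2+\Phi(\sigma)+3u_2^2+2\sigma\mathcal G
\]
satisfies $\mathcal L'\le-\sigma\big((\sigma-1)^2+\frac12u_2^2+9S\big)$. Consequently, on $[0,T_*)$,
\begin{equation}\label{apriori}
c\le\sigma\le C,\qquad |u_2|+\mathcal G\le C,\qquad \int_0^{T_*}\big((\sigma-1)^2+u_2^2+S\big)\,dt\le C .
\end{equation}
\end{proposition}
\begin{proof}
The two expressions agree by Lemma \ref{static}. By \eqref{ode},
\[
(2\sigma u_3)'=-2\gamma_0\sigma u_3+\sigma(u_2^2-1-2\sigma^2+2P_0-12S).
\]
By \eqref{Q} and Young's inequality,
\[
2Q=2\sigma Q+2(1-\sigma)Q\le2\sigma(\sigma'+S_0)+\frac{2(1-\sigma)^2}\sigma P_0+\sigma(2S-S_0).
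\]
We combine these with \eqref{Aprime} and Lemma \ref{static}. The terms in $u_3$ cancel, and
\[
(2\langle A\rangle+2\sigma u_3)'\le-(3\gamma_0-\sigma)u_2^2-\sigma(10S-S_0)+X,
\]
where
\[
X=-\gamma_0(\sigma^2-2\sigma-1)-\sigma-2\sigma^3+2\sigma\sigma'+(4\sigma^2-2)\frac{P_0}\sigma .
\]
Substituting $P_0=\sigma^2/2-\sigma'$ and $\gamma_0=\sigma-\sigma'/\sigma$ gives $X=-\sigma(\sigma-1)^2-(\sigma+2-1/\sigma)\sigma'$. Since $\gamma_0\ge\sigma/2$ and $S_0\le S$, the claim follows.
\end{proof}

\section{The basin of the ground states}\label{sec4}

We keep the setting of Section \ref{sec3}, and constants may depend on $\omega_0$. Let $N=\sum_{m\ge1}\nu_m\zeta^m$. From $a_j=\nu_{j-1}-2\nu_j+\nu_{j+1}$ we get $\sum a_j\zeta^j=\sigma\zeta-\nu_1-2(1-\cos x)N$. Hence, with $h=-2\Re N$,
\begin{equation}\label{rep}
u=\sigma\sin x-2(1-\cos x)\Im N,\qquad \omega=-\sigma\sin x+\big((1-\cos x)h\big)_x .
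\end{equation}
Moreover $\|N\|_{L^4}\le C\|N\|_{H^{1/2}}\le C\sqrt S$.

\subsection{A local energy}
Let $\psi\ge0$ be a smooth even cutoff that equals $1$ near $0$, is nonincreasing in $|x|$, and is supported in $|x|\le R<\pi$. Suppose that on a time interval
\begin{equation}\label{hyp}
x\omega<0\quad\text{and}\quad \frac u{\sin x}\ge c_0>0\qquad\text{for }0<|x|\le R .
\end{equation}
Put $p=\omega_x+1$ and $E=\int\psi^2wp^2/(-\omega)\ge0$. By \eqref{Dt}, $(p^2/\omega)_t+(up^2/\omega)_x=2pHp$. Therefore
\[
E'=\int(\psi^2w)_x\,\frac{up^2}{-\omega}-2\int\psi^2w\,pHp .
\]
The first term is at most $-c_0E$, because $w'=-w/\sin x$ and the term containing $\psi'$ is nonpositive. In the second we write $\psi^2w=w-\chi$, where $\chi$ is smooth, and use \eqref{cotlar}. This gives
\begin{equation}\label{E}
E'\le-c_0E+2\pi(1+u_2^2)+\frac1{2\pi}\iint\mathcal M(x,y)p(x)p(y)\,dx\,dy,
\end{equation}
with the smooth kernel $\mathcal M=(\chi(x)-\chi(y))\cot\frac{x-y}2$. By \eqref{rep}, the last term is at most $C_\psi(1+S)$.

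\subsection{Uniform bounds}
\begin{proposition}\label{bound}
We have $T_*=\infty$ and $\|\omega(t)\|_{L^\infty}\le C$. There is $r>0$ such that for all $t\ge0$, \eqref{hyp} holds with $R=r$ and a fixed $c_0$, and $|\omega+x|\le|x|/4$ for $|x|\le r/2$.
\end{proposition}
\begin{proof}
Let $r$ be small; the constants in this proof do not depend on $r$. We assume that $\|\omega\|_{L^\infty}\le r^{-9/8}$ on $[0,T]$ and show that $\|\omega\|_{L^\infty}\le C/r$ there. For small $r$, the proposition then follows by continuity.

{\bf Step 1. The flow points away from the source.}
Let $0<x\le r$; the other side is symmetric. By \eqref{apriori}, $\beta_*(y)$ is comparable to $y$ on $(0,x)$. Also, the set of $y\in(0,x)$ where $\Phi(A/\sigma)+\mathcal D\ge\mu$ has measure at most $Cx^2/\mu$.

If $A>2\sigma$ or $\beta>2\beta_*$, then $\Phi(A/\sigma)+\mathcal D\ge c$. At all other points $|V|=B/A\ge c$ and $\beta$ is small, so $u_x\ge c$. Where $u_x<0$ we have $\beta>\pi/2$, hence $\mathcal D\ge c/x$, so this set has measure at most $Cx^3$. Since $\|u_x\|_{L^4}\le Cr^{-9/8}$,
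\[
u(x)\ge c(x-Cx^2)-Cr^{-9/8}x^{9/4}\ge cx/2 .
\]
In particular no zero can enter $0<|x|\le r$, and \eqref{hyp} holds with $R=r$.

{\bf Step 2. The vorticity near the source.}
Take $\psi=\psi_0(x/r)$, where $\psi_0$ equals $1$ on $[-\frac12,\frac12]$ and is supported in $[-1,1]$. Then $|\partial^j\chi|\le C(r+|x|)^{-1-j}$, and
\[
|\partial_x^i\partial_y^j\mathcal M|\le C(r+|x|)^{-1-i}(r+|y|)^{-1-j}\qquad(i,j\le2).
\]
To see this, use Taylor's formula when the distance from $x$ to $y$ is at most $(r+|x|)/2$, and differentiate directly otherwise.

Inserting \eqref{rep} and integrating by parts, we bound the last term of \eqref{E} by
\[
C\Big(\int\frac{1+|h|}{r+|x|}\,dx\Big)^2\le C\big(\log^2r+r^{-1/2}S\big).
\]
By \eqref{apriori}, $E\le Cr^{-1/2}$. Let $\mu=\sup_{|x|\le r/2}|\omega/x|$. The Cauchy--Schwarz inequality gives, for $|x|\le r/2$,
\[
|\omega+x|=\Big|\int_0^xp\Big|\le C(E\mu)^{1/2}|x|^{3/2}\le Cr^{1/4}\mu^{1/2}|x| .
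\]
Hence $|\omega+x|\le|x|/4$ and $\|\omega\|_{H^1(|x|\le r/2)}\le Cr^{1/2}$.

{\bf Step 3. The strain near the source.}
Let $\tilde\psi=\psi_0(2x/r)$. By Step 2, $\|H(\tilde\psi\omega)\|_{L^\infty}\le C$. For $|x|\le r/8$, the contribution of $(1-\tilde\psi)\omega$ to $u_x(x)-\sigma$ is $\int\kappa(y)\omega(y)\,dy$, where $|\partial^j\kappa|\le Cr(r+|y|)^{-2-j}$. By \eqref{rep},
\begin{equation}\label{strain}
|u_x|\le C(1+\sqrt S)\qquad\text{for }|x|\le r/8 .
\end{equation}

{\bf Step 4. Closing the bound.}
On the compact set $\{H\omega_0\ge0\}$ we have $|\omega_0(x)|\ge c|x|$. So Lemma \ref{riccati} gives $|\omega|\le C/r$ on all trajectories that start in $|x|\ge r/32$.

On any other trajectory $|\omega|\le r$ until it reaches $|x|=r/8$. If it does, let $I$ be the time interval in which it travels from $|x|=r/32$ to $|x|=r/8$. By Step 2 and \eqref{Dt},
\[
\log2\le\int_Iu_x\,dt\le\log7 .
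\]
The lower bound, \eqref{strain} and \eqref{apriori} imply $|I|\ge c$. The upper bound then gives a time in $I$ at which $u_x\le C$. At that time $|\omega|$ is comparable to $r$, so Lemma \ref{riccati}(2) yields $|\omega|\le C/r$ afterwards.
\end{proof}

\subsection{Proof of Theorem \ref{basin}}
Let $\eta=\omega+\sin x$ and $v=u-\sin x$.

{\bf Step 1. Weak convergence.}
By \eqref{apriori} and \eqref{rep}, $\int_0^\infty\|\eta\|_{H^{-1}}^2\,dt<\infty$. Also $\eta$ is bounded in $L^2$, and $\eta_t=2u_x\omega-(u\omega)_x$ is bounded in $H^{-1}$. Hence $\eta\to0$ in $H^{-1/4}$. It follows that $v\to0$ and $F_1\to1$ uniformly. In particular $\liminf_{t\to\infty}\min P\ge\frac12$.

{\bf Step 2. Convergence away from $\pi$.}
Fix a small $\delta>0$. For large $t$, $u/\sin x$ is bounded below on $0<|x|\le\pi-\delta/3$. The sinks therefore leave this set, and \eqref{hyp} holds with $R=\pi-\delta/3$.

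By \eqref{E} and \eqref{apriori}, $\omega$ is bounded in $H^1(|x|\le\pi-2\delta/3)$. So $V$ is bounded in $H^1(|x|\le\pi-\delta)$. With Step 1, this gives $V\to e^{ix}$ uniformly on $|x|\le\pi-\delta$.

{\bf Step 3. The region near $\pi$.}
Let $J=[\pi-\delta,\pi+\delta]$. After some time $t_\delta$, the flow points into $J$ at its endpoints, and there
\begin{equation}\label{sink}
u_x\le-\cos2\delta,\qquad |\omega|\le2\delta .
\end{equation}
We may also assume that $P\ge\frac12\cos^2\delta$ everywhere. Then \eqref{ric} gives $D_tu_x\le-c_\delta<0$ whenever $-\cos2\delta\le u_x\le0$. So trajectories that enter $J$ after $t_\delta$ keep the bounds \eqref{sink}.

The trajectories lying in $J$ at time $t_\delta$ all have $u_x<0$ after a common time, by Lemma \ref{riccati} and compactness. After a further fixed time they satisfy \eqref{sink} too. Since $\delta$ is arbitrary,
\begin{equation}\label{small}
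\|\eta\|_{L^\infty}+\|(v_x)_+\|_{L^\infty}+\|vw\|_{L^\infty}\to0 .
\end{equation}

{\bf Step 4. Exponential decay.}
Let $q=\eta_x$ and $\mathcal E=\int\rho q^2$. Here $q(0)=0$, $Hq(0)=u_2$, and $D_tq=\omega Hq-(\eta+v)\sin x$. Using \eqref{cotlar},
\[
\frac12\mathcal E'=\frac12\int\rho\,(-1+v_x-vw)q^2+\pi u_2^2+\int\rho\,\eta\,qHq-\int wq(\eta+v).
\]
By \eqref{iso}, $\int\rho(Hq-u_2)^2=\mathcal E$. Since also $|\eta|\le C|x|$, the third term is at most $\|\eta\|_{L^\infty}\mathcal E+C|u_2|\mathcal E^{1/2}$. So for large $t$, by \eqref{small},
\[
\mathcal E'\le-\tfrac12\mathcal E+Cu_2^2+C\|\eta\|_{L^2}^2 .
\]
As $u_2\in L^2(0,\infty)$, we get $\mathcal E\to0$.

Now $\eta_t=L\eta-[v,\eta]$. By \eqref{LLR} and Lemma \ref{lin},
\[
\frac d{dt}\|\eta\|_Y\le\big(-\tfrac38+C\|\eta\|_Y\big)\|\eta\|_Y .
\]
Hence $\|\eta\|_{H^1}\le Ce^{-t/3}$. The bound in $H^{3/2}$ follows from Lemma \ref{Jlem}.

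{\bf Step 5. The converse.}
Let $\omega_0\in\mathcal B^+$. Rotating by the phase of $V_1$, we may assume that $\omega\to-b\sin x$ in $H^1$. Then $V\to be^{ix}$ in $C^{1/2}$. Let $I=[-\pi/4,\pi/4]$. For $t\ge t_0$ we have $u_x\ge b/2$ on $I$, all zeros outside $I$ are sinks, and the values $\omega(\pm\pi/4)$ have opposite signs and stay away from zero.

So $I$ contains a zero, and no zero can leave $I$. Two zeros in $I$ would separate exponentially, so there is exactly one. Consider a nearby trajectory, at distance $d(t)$ from this zero. While it stays in $I$,
\[
d'\ge bd/2,\qquad |D_t\log(|\omega|/d)|\le Cd^{1/2}.
\]
When it exits, $|\omega|/d\ge c$. Hence $|\omega|/d\ge c'$ at time $t_0$, uniformly as $d(t_0)\to0$. The zero is therefore simple, and $\omega(t_0)\in\mathcal X^+$.\qed

\section{Connecting orbits}\label{sec5}

We first show that the limiting amplitude can be chosen freely.

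\begin{lemma}\label{slope}
Let $f\in\mathcal X^+$ have its source at $0$, and let $b>0$. There are $f_n\in\mathcal X^+$ with $f_n'(0)=-b$ and $f_n\to f$ in $H^{3/2}$. They have the same zeros and the same source as $f$, and they are two-nodal if $f$ is.
\end{lemma}
\begin{proof}
Let $0\le\psi\le1$ be a cutoff supported near $0$, with $\psi(0)=1$. The functions $h_j=f\,\psi(2^jx)$ satisfy $\|h_j\|_{H^1}\le C2^{-j/2}$ and $\|h_j\|_{H^2}\le C2^{j/2}$. So $|(h_i,h_j)_{H^{3/2}}|\le C2^{-|i-j|/2}$. Set
\[
f_n=f+\Big(\frac b{|f'(0)|}-1\Big)\frac1n\sum_{j=n}^{2n-1}h_j+c_n\varphi .
\]
Here $\varphi$ is a fixed bump supported where $f\ne0$, and $c_n\to0$ restores the zero mean. Then $\|f_n-f\|_{H^{3/2}}\le Cn^{-1/2}$. For large $n$ the quotient $f_n/f$ extends to a smooth positive function, and $Hf_n$ is uniformly close to $Hf$.
\end{proof}

The $H^2$ norm of a relaxing solution may grow. The next lemma shows that any such growth is confined to the sinks.

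\begin{lemma}\label{conormal}
Let $\omega_0\in\mathcal X^+$ with $b=1$. In the gauge where one chosen sink stays at $x=\pi$, the function $\eta=\omega+\sin x$ satisfies
\[
\|\eta\|_{H^1}+\|\cos\tfrac x2\;\eta_{xx}\|_{L^2}\le Ce^{-t/3}\qquad(t\ge0).
\]
\end{lemma}
\begin{proof}
In the gauge of Section \ref{sec4}, a sink $y(t)$ stays outside $|x|\le r$ and satisfies $|\sin y|\le Ce^{-t/3}$. So the change of gauge is a rotation by $O(e^{-t/3})$, and the $H^1$ bound survives.

In the new gauge $u=\sin x+v$ with $v(\pi)=0$. By \eqref{Dt}, the function $m=\omega_{xx}+\omega=\eta_{xx}+\eta$ solves
\[
D_tm+u_xm=\omega Hm+G,\qquad G=\omega_xH\omega_x+\omega H\omega .
\]
Let $\chi=1+\cos x$ and $M^2=\int\chi m^2$. Then
\[
MM'=\frac12\int(u\chi_x-u_x\chi)m^2+\int\chi\omega\,mHm+\int\chi mG .
\]
In the first term, $u\chi_x-u_x\chi\le(-1+C\|v_x\|_{L^\infty})\chi$.

The function $m$ has no Fourier modes $|n|\le1$. So $mHm$ and $m^2-(Hm)^2$ have no modes $|n|\le3$. This gives $\int\chi\sin x\,mHm=0$ and $\int\chi(Hm)^2=M^2$. The second term is therefore at most $\|\eta\|_{L^\infty}M^2$.

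Finally, $G$ vanishes for $\omega=-\sin x$, and $\|\sqrt\chi\,\eta_x\|_{L^\infty}\le C(M+\|\eta\|_{H^1})$. Hence $\|\sqrt\chi\,G\|_{L^2}\le C\|\eta\|_{H^1}(1+M)$. Altogether
\[
M'\le\big(-\tfrac12+Ce^{-t/3}\big)M+Ce^{-t/3},
\]
which proves the lemma.
\end{proof}

Applying $\mathcal R$ to such a solution gives one that emerges from the ground state. It can be shadowed over an arbitrarily long time.

\begin{proposition}\label{shadow}
Let $\omega^-=-\sin x+\xi$ be a smooth solution for $t\le0$, with $\omega^-(0,t)=u^-(0,t)=0$ and
\[
\|\xi\|_{H^1}+\|\sin\tfrac x2\;\xi_{xx}\|_{L^2}\le Ke^{t/3}.
\]
Let $\phi_0$ be smooth, of zero mean, equal to zero on $[-\pi/3,\pi/3]$, and such that $\|\phi_0\|_{H^1}\le Ke^{-T/3}$. If $T$ is large, depending on $K$, then the solution with $\omega(-T)=\omega^-(-T)+\phi_0$ and $u(0,t)=0$ exists on $[-T,0]$, and
\[
\|\omega(0)-\omega^-(0)\|_{H^1}+\int_{-T}^0\|\omega-\omega^-\|_{H^1}\,dt\le C(K)e^{-T/15}.
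\]
\end{proposition}
\begin{proof}
Let $\phi=\omega-\omega^-$, $v=u-u^-$ and $z=u-\sin x$. Then
\[
\phi_t=L\phi-[z,\phi]-[v,\xi].
\]
We work on the maximal interval $[-T,t_1)\subset[-T,0]$ on which the solution exists and $\int_{-T}^t\|\phi\|_{H^1}\le1$. Put $\epsilon(t)=e^{t/3}+\|\phi\|_{H^1}$. Then $\int\epsilon\,dt\le4$ and $\|z\|_{H^2}\le C\epsilon$.

{\bf Step 1. The decaying part.}
Let $\phi_1$ solve the linear equation
\[
\partial_t\phi_1=L\phi_1-[z,\phi_1]+\mu(t)(1-\cos x),\qquad \phi_1(-T)=\phi_0,\qquad \mu=\frac1{2\pi}\int[z,\phi_1].
\]
This is a transport equation with smooth coefficients and bounded nonlocal terms, so $\phi_1$ is smooth. The equation preserves the zero mean and the conditions $\phi_1(0)=\partial_x\phi_1(0)=0$. The last term is invisible in $(\cdot,\cdot)_Y$.

By \eqref{LLR} and Lemma \ref{lin}, $\frac d{dt}\|\phi_1\|_Y\le(-\frac38+C\epsilon)\|\phi_1\|_Y$. Since $\phi_0$ vanishes near $0$, we have $\|\phi_0\|_Y\le C\|\phi_0\|_{H^1}$. Hence
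\begin{equation}\label{phi1}
\|\phi_1(t)\|_{H^1}\le Ce^{-T/3}e^{-(t+T)/3}.
\end{equation}

{\bf Step 2. The growing part.}
The remainder $\phi_2=\phi-\phi_1$ has zero mean, vanishes at $x=0$, and solves
\[
\partial_t\phi_2=L\phi_2-[z,\phi_2]-[v,\xi]-\mu(1-\cos x),\qquad \phi_2(-T)=0 .
\]
Because $v(0)=0$, we have $|v|\le C\|\phi\|_{H^1}|\sin\frac x2|$. The weighted bound on $\xi_{xx}$ then gives
\[
\|[v,\xi]\|_{H^1}\le Ce^{t/3}\|\phi\|_{H^1}.
\]
Also $|\mu|\le C\epsilon\|\phi_1\|_{H^1}$. By Lemma \ref{lin},
\[
\frac d{dt}\|\phi_2\|_Z\le\big(\tfrac35+C\epsilon\big)\|\phi_2\|_Z+C\epsilon\|\phi_1\|_{H^1}.
\]
By \eqref{phi1}, the last term is at most $Ce^{-2T/3}+C\|\phi_1\|_{H^1}\|\phi_2\|_Z$, and $\int\|\phi_1\|_{H^1}\,dt\le C$. Gronwall's inequality yields
\[
\|\phi_2(t)\|_Z\le Ce^{-2T/3}e^{3(t+T)/5}=Ce^{-T/15}e^{3t/5}.
\]
For large $T$, this and \eqref{phi1} improve the bootstrap assumption and keep $\|\omega\|_{H^1}$ bounded. So the solution reaches $t=0$ with the stated estimate.
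\end{proof}

\begin{proof}[Proof of Theorem \ref{connect}]
{\bf Step 1. Two-nodal data.}
Let $f$ be two-nodal. Rotate it so that $f>0$ on $(0,x_0)$ and $f<0$ on $(x_0,2\pi)$. Since $f$ has zero mean,
\[
Hf(0)=-\frac1{2\pi}\int_0^{2\pi}f(y)\Big(\cot\frac y2-\cot\frac{x_0}2\Big)dy<0 .
\]
In the same way $Hf(x_0)>0$. So $\pm f\in\mathcal X^+$, and $f\in\mathcal B^+\cap\mathcal B^-$ by Theorem \ref{basin} and time reversal.

{\bf Step 2. Reductions.}
By Theorem \ref{basin} and Lemma \ref{cont}, we may move $f$ forward and $g$ backward along their orbits. So we assume that $f\in\mathcal X^+$ and $-g\in\mathcal X^+$; for two-nodal data no move is needed. By Lemma \ref{slope}, we may also assume that both have slope $-1$ at their source.

Let $\omega^+$, $t\ge0$, be the solution of $f$ in the gauge of Lemma \ref{conormal}. Let $\omega^-$, $t\le0$, be the image under $\mathcal R$ of the solution of $-g$ in that gauge. Then $\omega^+(0)$ and $\omega^-(0)$ are rotations of $f$ and $g$. Both $\omega^-$ and $\mathcal R\omega^+$ satisfy the hypotheses of Proposition \ref{shadow}.

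{\bf Step 3. Gluing.}
Take a smooth $0\le\chi\le1$ equal to $1$ on $|x|\le\pi/3$ and to $0$ on $|x|\ge2\pi/3$. Take a bump $\varphi$ supported in $(\pi/3,2\pi/3)$. Define
\[
\omega_*=\chi\,\omega^-(-T)+(1-\chi)\,\omega^+(T)+c_T\varphi,
\]
where $c_T=O(e^{-T/3})$ makes the mean zero. The difference $\omega_*-\omega^-(-T)$ vanishes on $|x|\le\pi/3$. The difference $\omega_*-\omega^+(T)$ vanishes on $|x-\pi|\le\pi/3$. Both are $O(e^{-T/3})$ in $H^1$.

Let $\omega$ be the solution with $\omega(T)=\omega_*$. We apply Proposition \ref{shadow} forward in time to $\omega^-$, and backward in time, through $\mathcal R$, to $\omega^+$. It shows that $\omega$ exists on $[0,2T]$, and that
\[
\dist_1(\omega(0),f)+\dist_1(\omega(2T),g)\le Ce^{-T/15},\qquad \int_0^{2T}\dist_1(\omega,\sin x)\,dt\le C .
\]

By Theorem \ref{basin}, $\omega_*$ is bounded in $H^{3/2}$ uniformly in $T$. By Lemma \ref{Jlem}, so are $\omega(0)$ and $\omega(2T)$. Interpolation gives convergence in $\dist_s$ as $T\to\infty$, for every $s<3/2$. A final rotation makes $\omega(0)$ close to $f$ itself.

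Suppose that $f$ and $g$ are two-nodal. Then for large $T$ each of $\omega^\pm(\pm T)$ has one simple zero near $0$ and one near $\pi$, and no others. The same holds for $\omega_*$. So $\omega$ is two-nodal, and it is global by Step 1.
\end{proof}

\section{Mixing and generic solutions}\label{sec6}

\begin{proof}[Proof of Theorem \ref{mixing}]
Two-nodal functions are dense in $\mathcal K^s$. Indeed, let $0\ne f\in\mathcal K^s$ evolve by the heat equation. The number of sign changes does not increase, and multiple zeros occur only at a discrete set of positive times \cite{A}. Since the mean is zero, the solution is two-nodal at all other positive times. The function $0$ is the limit of $\varepsilon\sin x$. Statement (1) now follows from Theorem \ref{connect}.

For (2), let $\{g_j\}$ be a countable dense set of two-nodal functions. Consider the data whose solution exists up to some time $T\ge n$ and satisfies $\dist_s(\omega(T),g_j)<1/n$. Let $\mathcal U_{j,n}$ be the interior of this set in $\mathcal K^s$. By (1) and Lemma \ref{cont}, $\mathcal U_{j,n}$ is dense. Since $\mathcal K^s$ is complete, $\bigcap_{j,n}\mathcal U_{j,n}$ is a dense $G_\delta$, and its elements have the required property.

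For (3), fix a rational $b>0$. By Lemma \ref{slope} and Theorem \ref{basin}, the smooth data that converge to a ground state of amplitude $b$ are dense in $\mathcal K^{3/2}$. By Lemma \ref{cont} with $s=1$, the data with $\dist_1(\omega(T),b\sin x)<1/n$ for some $T\ge n$ therefore contain an open dense subset of $\mathcal K^{3/2}$. Intersecting over $b$ and $n$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{nointegral}]
Let $\mathcal I$ be such a function. By Theorem \ref{mixing}(1) and continuity, $\mathcal I(g)\le\mathcal I(f)$ for all $f,g\in\mathcal K^s$.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{Jlem}]
Let $\lambda_n=(n-1)^2(n+1)$, and write $n=j+k$. By \eqref{fourier},
\[
\mathcal J'=\Re\sum_{j,k\ge1}c(j,k)V_jV_k\bar V_n ,
\]
where, after symmetrization in $j$ and $k$,
\begin{align*}
2c(j,k)&=-\lambda_n\frac{(j-k)^2}{jk}+\lambda_j\frac{j(n+k)}{kn}+\lambda_k\frac{k(n+j)}{jn}\\
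&=\frac{jk(j^2+4jk+k^2)}n-(j^2+jk+k^2)\Big(1+\frac2n\Big)+3 .
\end{align*}
This vanishes if $j=1$ or $k=1$, and $|c(j,k)|\le Cjkn$. With $F=\sum_{j\ge2}j|V_j|\zeta^j$ we obtain
\[
|\mathcal J'|\le C\|F\|_{L^3}^3\le C\|F\|_{L^2}\|F\|_{L^4}^2\le C\|F\|_{L^2}\|F\|_{H^{1/2}}^2 .
\]
Finally, $\|F\|_{L^2}\le C\dist_1(\omega,\sin x)$ and $\|F\|_{H^{1/2}}^2\le C\mathcal J$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{A} S. Angenent, The zero set of a solution of a parabolic equation, J. Reine Angew. Math. 390 (1988), 79--96.
\bibitem{BKP} M. Bauer, B. Kolev, S. C. Preston, Geometric investigations of a vorticity model equation, J. Differential Equations 260 (2016), 478--516.
\bibitem{Chen} J. Chen, On the regularity of the De Gregorio model for the 3D Euler equations, J. Eur. Math. Soc. 27 (2025), 1619--1677.
\bibitem{CHH} J. Chen, T. Y. Hou, D. Huang, On the finite time blowup of the De Gregorio model for the 3D Euler equations, Comm. Pure Appl. Math. 74 (2021), 1282--1350.
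\bibitem{CLM} P. Constantin, P. D. Lax, A. Majda, A simple one-dimensional model for the three-dimensional vorticity equation, Comm. Pure Appl. Math. 38 (1985), 715--724.
\bibitem{DG} S. De Gregorio, On a one-dimensional model for the three-dimensional vorticity equation, J. Stat. Phys. 59 (1990), 1251--1263.
\bibitem{EJ} T. M. Elgindi, I.-J. Jeong, On the effects of advection and vortex stretching, Arch. Ration. Mech. Anal. 235 (2020), 1763--1817.
\bibitem{GJ} J. Guo, Q. Jiu, Stability and instability on the De Gregorio modification of the Constantin--Lax--Majda model, arXiv:2506.02800.
\bibitem{HQS} T. Y. Hou, X. Qin, P. Song, The periodic generalized Constantin--Lax--Majda equation II: global regularity and singularity formation, arXiv:2611.36523.
\bibitem{JSS} H. Jia, S. Stewart, V. \v Sver\'ak, On the De Gregorio modification of the Constantin--Lax--Majda model, Arch. Ration. Mech. Anal. 231 (2019), 1269--1304.
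\bibitem{LLR} Z. Lei, J. Liu, X. Ren, On the Constantin--Lax--Majda model with convection, Comm. Math. Phys. 375 (2020), 765--783.
\bibitem{OSW} H. Okamoto, T. Sakajo, M. Wunsch, On a generalization of the Constantin--Lax--Majda equation, Nonlinearity 21 (2008), 2447--2461.
\bibitem{PC} M. M. G. Pascual-Caballo, On the instability of De Gregorio excited states, arXiv:2610.03287.
\end{thebibliography}
\end{document}
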